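\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[round]{natbib}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exm}{Example}
\newtheorem{assmp}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tsp}{\mathsf{T}}
\newcommand{\rN}{\mathcal{N}}
\newcommand{\FI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}[1]{\mathbb{R}^{#1}}

\begin{document}

\title{Confidence Regions Near Arbitrary Singularities of the Fisher
Information With Applications to Mixed Models}
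\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that inverting the score test standardized by expected
information gives asymptotically correct uniform coverage probability in
real-analytic models, under a moment condition and with no condition on where
or how the Fisher information is singular. Earlier general results require the
singularities to lie along coordinate hyperplanes, and give no rate. For
independent and identically distributed observations the coverage error is of
the optimal order $1/n$ if the data are smoothly distributed or the test has at
least five degrees of freedom. Coverage is also uniformly correct when nuisance
parameters with nonsingular information are estimated by constrained maximum
likelihood. This holds even if they are on the boundary and the efficient
information cannot be estimated with vanishing relative error. Counterexamples
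show that analyticity cannot be replaced by infinite differentiability, that
the nuisance estimator cannot be an arbitrary root-$n$ consistent one, and that
the nuisance information cannot be allowed to be singular. The results apply to
linear and generalized linear mixed models and to finite mixtures.
\end{abstract}

\section{Introduction}

The parameter values of most interest in a model are often critical, meaning
the Fisher information is singular there. A random effect with scale zero, a
vanishing vector of factor loadings, and two coinciding mixture components are
examples. Near critical points, the limits of Wald and likelihood ratio
statistics depend on how fast the true parameter approaches them
\citep{RCBR00, B03}. \citet{B03}, for one parameter, and \citet{EB22}, for
several, showed that the score statistic standardized by expected information
can avoid this problem. The main result of the latter paper, its Theorem 2.4,
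is that the resulting confidence region $\mathcal R_n(\alpha)$ satisfies
\begin{equation}\label{eq:cover}
 \lim_{n\to\infty}\sup_{\theta\in C}
 \bigl|\pr_\theta\{\theta\in\mathcal R_n(\alpha)\}-(1-\alpha)\bigr|=0
\end{equation}
for compact subsets $C$ of the parameter set. It assumes that each vanishing
eigenvalue of the information is tied to one coordinate. The score in a fixed
direction must vanish on a coordinate hyperplane, and derivatives across these
hyperplanes must restore full rank. No rate of convergence is given.

Later work has gone in two directions. \citet{ZEM25} and \citet{EB26} give
normal approximations for the score in Gaussian linear mixed models, including
dependent designs that are not treated here. \citet{SE26a} treat nuisance
parameters in general models. They assume that the standardized score is
asymptotically normal along sequences of parameters, and that estimating the
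nuisance parameter leaves the efficient score and the efficient information
asymptotically unchanged. \citet{SE26b} verify those conditions in linear mixed
models. We know of no result that gives \eqref{eq:cover} at general
singularities.

We show that in analytic models no structure needs to be assumed. The score can
always be written locally as a non-random matrix, which carries the
singularity, times a well-behaved random vector that may have more elements
than there are parameters (Theorem \ref{thm:factor}). Any such factorization
gives \eqref{eq:cover}, with the error bounds available in regular models
(Theorem \ref{thm:main}), and the setting of \citet{EB22} is a special case.
Those authors also conjectured that their results extend to nuisance parameters
whose block of the information is not nearly singular. Theorem \ref{thm:nuis}
proves this at general singularities, where the stability conditions of
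\citet{SE26a} can fail. The same statement for singular nuisance blocks is
false (Example \ref{ex:sing}).

Several of the ideas have precedents. \citet{W09} uses resolution of
singularities to factor the log-likelihood ratio of an analytic model at a
fixed true distribution. Our true parameter moves, and we instead use the
finite generation of a module of power series. This is close to the use of
Bautin ideals by \citet{FY97}, and it rests on the Grauert--Hironaka division
theorem \citep[see][]{G79}. For nuisance parameters we condition on an
estimated direction that is independent of the residual, as \citet{K02} and
\citet{M03} do for weak instruments.

Section \ref{sec:general} contains the general theory, Section \ref{sec:mixed}
applies it to mixed models, and Section \ref{sec:final} lists what remains
open. First, an example shows why the earlier theory is not enough.

\begin{exm}\label{ex:factor}
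Let $Y_i=\theta W_i+E_i$, where $\theta\in\R d$, $d\ge2$, and $W_i\in\R{}$ and
$E_i\in\R d$ are independent and standard normal. With
$\Omega=I_d+\theta\theta^\tsp$, the score for one observation is
\[
 s(\theta;y)=\Omega^{-1}(yy^\tsp-\Omega)\Omega^{-1}\theta ,
\]
so the origin is critical. Let $\theta=tu$ with $\|u\|=1$ and $t\ne0$, and put
$z=\Omega^{-1/2}y$. The score is an invertible linear transformation of
$(zz^\tsp-I_d)u$, whose covariance matrix is $I_d+uu^\tsp$. Hence, as $t\to0$,
the score statistic tends to
\[
 \|Su\|^2-(u^\tsp Su)^2/2,\qquad S=n^{-1/2}\sum_{i=1}^n(y_iy_i^\tsp-I_d).
\]
The limit depends on $u$. The assumptions of \citet{EB22} imply a continuous
extension, so they fail here. On the other hand, the score is a matrix linear
in $\theta$ times the vector of the $d(d+1)/2$ distinct elements of
$\Omega^{-1}(yy^\tsp-\Omega)\Omega^{-1}$, and that vector has a nonsingular
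covariance matrix at every $\theta$. We will see that this structure is
general.
\end{exm}

\section{Inference near arbitrary critical points}\label{sec:general}

\subsection{Definitions and assumptions}

Let $Y_1,Y_2,\dots$ be independent, where $Y_i$ has density $f^i_\theta$
against a measure $\gamma_i$ and $\theta\in\Theta\subseteq\R d$. Write
$s^i(\theta;y_i)$ for the score of one observation and $\FI^i(\theta)$ for its
covariance matrix, and put $s_n=\sum_{i\le n}s^i$ and
$\FI_n=\sum_{i\le n}\FI^i$. For identically distributed observations, all
functions indexed by $i$ are taken to be the same and the index is dropped. The
letter $K$ denotes finite constants that may change between occurrences.

\begin{assmp}\label{a:basic}
The densities are positive, and $f^i_\theta(y_i)$ and $s^i(\theta;y_i)$ are
continuous in $\theta$. The score gives the derivative of $\log f^i_\theta$
along line segments in $\Theta$, and $\E_\theta\{s^i(\theta;Y_i)\}=0$.
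\end{assmp}

By Scheff\'e's theorem, the distribution of $Y_i$ is then continuous in total
variation. Together with uniform integrability this gives a fact we use often:
if $\theta_k\to\theta$ and $\varphi_k\to\varphi$ pointwise, then
\begin{equation}\label{eq:ui}
 \sup_k\E_{\theta_k}|\varphi_k(Y_i)|^{1+\epsilon}<\infty
 \text{ for some }\epsilon>0
 \quad\Longrightarrow\quad
 \E_{\theta_k}\varphi_k(Y_i)\to\E_\theta\varphi(Y_i).
\end{equation}

Let $T_n^+(\theta)=s_n(\theta)^\tsp\FI_n(\theta)^+s_n(\theta)$, where the plus
sign denotes the Moore--Penrose inverse. Since a continuous extension to
critical points need not exist, we allow any limit.

\begin{defn}\label{def:stat}
For each $\theta$ and $n$, choose a non-random sequence $\theta_k\to\theta$ in
$\Theta$ along which $\FI_n(\theta_k)$ has constant rank $r=r(\theta)$ and
$T_n^+(\theta_k)$ converges almost everywhere. Call the limit $T_n(\theta)$,
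and let
\[
 \mathcal R_n(\alpha)=\{\theta\in\Theta:T_n(\theta)\le q_{r(\theta),1-\alpha}\},
\]
where $q_{r,1-\alpha}$ is the $1-\alpha$ quantile of $\chi^2_r$.
\end{defn}

The constant sequence is always allowed. Under our assumptions, Lemma
\ref{lem:rep} shows that every choice gives the usual statistic at non-critical
points, and that $r\equiv d$ is possible if those points are dense. The
continuous extension of \citet{EB22}, when it exists, is such a choice. Points
with $r(\theta)=0$ are always in the region, so we assume $r\ge1$.

The next assumption is the one from which coverage will be derived.

\begin{assmp}\label{a:factor}
For the given $\theta_0\in\Theta$ and exponent $p>2$, there are a relatively
open neighborhood $B\subseteq\Theta$ of $\theta_0$, integers $m$ and $n_0$, and
functions $A(\theta)\in\R{d\times m}$ and $g^i(\theta;y_i)\in\R m$, continuous
in $\theta$, such that for all $\theta\in B$ and all $i$:
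\begin{enumerate}
\item[(i)] $s^i(\theta;y_i)=A(\theta)g^i(\theta;y_i)$ outside a null set not
depending on $\theta$;
\item[(ii)] $\E_\theta\|g^i(\theta;Y_i)\|^p\le K$;
\item[(iii)] $\FI_n(\theta)\succeq K^{-1}nA(\theta)A(\theta)^\tsp$ for
$n\ge n_0$.
\end{enumerate}
\end{assmp}

It need not be checked directly, because it follows from the next assumption,
which does not mention critical points.

\begin{assmp}\label{a:analytic}
For the given $\theta_0$ and $p>2$, there is a polydisc
$D\subseteq\mathbb C^d$ centered at $\theta_0$ such that, for
$\theta\in D\cap\Theta$ and all $i$:
\begin{enumerate}
\item[(i)] $s^i(\theta;y_i)=w^i(\theta;y_i)u^i(\theta;y_i)$, where $w^i$ is a
positive scalar and $u^i(\cdot;y_i)$ is holomorphic on $D$ and real at real
points;
\item[(ii)] $w^i(\cdot;y_i)$ and its Lipschitz constant are bounded by some
$\bar w^i(y_i)$, and $M_i(y_i)=\bar w^i(y_i)\sup_{z\in D}\|u^i(z;y_i)\|$
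satisfies $\E_\theta\{M_i(Y_i)^p\}\le K$;
\item[(iii)] $n\FI^i(\theta)\preceq K\FI_n(\theta)$ whenever $i\le n$.
\end{enumerate}
\end{assmp}

Taking $w^i=1$ covers analytic scores. Taking $w^i=1/f^i_\theta$ covers
analytic densities, whose complex zeros may come arbitrarily close to
$\theta_0$ as $y_i$ varies. Condition (iii) says no observation dominates. It
is automatic for identically distributed observations, and it follows from
Assumption 3 of \citet{EB22}.

\subsection{Factoring the score}

\begin{thm}\label{thm:factor}
Under Assumption \ref{a:basic}, Assumption \ref{a:analytic} implies Assumption
\ref{a:factor} with the same $p$. Moreover, $A$ is real-analytic, and
$g^i(\cdot;y_i)$ and its Lipschitz constant are bounded by $KM_i(y_i)$. If
$w^i$, $u^i$ and their gradients in $y_i$ are jointly continuous, the same
holds for $g^i$.
\end{thm}

The proof needs some notation and a lemma. Let $\cO$ be the ring of convergent
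real power series in $d$ variables. It is Noetherian, and its units are the
series with nonzero constant term. For $\rho\in(0,\infty)^d$, let $\cB_\rho$ be
the Banach algebra of series $F=\sum_\beta F_\beta z^\beta$ with
$\|F\|_\rho=\sum_\beta|F_\beta|\rho^\beta<\infty$. The lemma is a known form of
the division theorem \citep[see][]{G79}. We prove the version we need.

\begin{lem}\label{lem:div}
Let $A$ be a $d\times m$ matrix over $\cO$ and let $N=A\cO^m$. There are
arbitrarily small $\rho$ for which some bounded linear map
$Q:\cB_\rho^d\to\cB_\rho^m$ satisfies $AQF=F$ for all $F\in N\cap\cB_\rho^d$.
\end{lem}

\begin{proof}
Pick positive numbers $\omega_1,\dots,\omega_d,\omega_1',\dots,\omega_d'$ that
are linearly independent over the rationals. Give the monomial $z^\beta e_j$
the weight $\omega^\tsp\beta+\omega_j'$, where $e_j$ is a standard basis
vector. Weights are distinct, and every nonzero $F\in\cO^d$ has a monomial of
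least weight, called its initial monomial. For $\tau\in(0,1)$ put
$\rho_j=\tau^{\omega_j}$, and give $\cB_\rho^d$ the equivalent norm
$\|F\|=\sum_{\beta,j}|F_{\beta j}|\tau^{\omega^\tsp\beta+\omega'_j}$.

Let $\mathcal E$ be the set of initial monomials of elements of $N$. It is
closed under multiplication by any $z^\beta$. By Dickson's lemma, there are
finitely many $b_l=Ac_l\in N$, with initial terms $x_l\in\mathcal E$, such that
each element of $\mathcal E$ is a multiple of some $x_l$. Assign each element
to one such $l$. Sorting the terms of $F\in\cB^d_\rho$ accordingly defines
linear maps $q_l$ and $R$ with
\[
 F=\sum_l(q_lF)x_l+RF,\qquad \sum_l\|q_lF\|_\rho\|x_l\|\le\|F\|,
\]
where $RF$ has no monomial in $\mathcal E$. For small $\tau$ we have
$c_l\in\cB_\rho^m$ and $\|b_l-x_l\|\le\|x_l\|/2$ for every $l$, since all terms
of $b_l-x_l$ have greater weight than $x_l$. The operator
$UF=\sum_l(q_lF)(b_l-x_l)$ then has norm at most $1/2$. With $G=(I+U)^{-1}F$,
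\[
 F=G+UG=\sum_l(q_lG)b_l+RG.
\]
If $F\in N$, then $RG\in N$. It has no monomial in $\mathcal E$, so it is zero.
Take $QF=\sum_l(q_lG)c_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Translate so that $\theta_0=0$. For each $i$ and bounded measurable $\phi$, the
function
\[
 F_{i,\phi}(z)=\E_0\{\phi(Y_i)w^i(0;Y_i)u^i(z;Y_i)\}
\]
is holomorphic on $D$. Let $N\subseteq\cO^d$ be the module generated by all
these functions. Because $\cO$ is Noetherian, finitely many of them generate
$N$. Choose a smallest such collection $a_j=F_{i_j,\phi_j}$, $j=1,\dots,m$, and
let $A=[a_1,\dots,a_m]$. If $N=\{0\}$, the scores vanish near the origin and
there is nothing to prove.

Take $Q$ from Lemma \ref{lem:div}, with $\rho$ less than half the polyradius of
$D$. Cauchy's estimates show that the norm of $u^i(\cdot;y_i)$ in $\cB^d_\rho$
is at most $K\sup_D\|u^i(\cdot;y_i)\|$. Thus $F_{i,\phi}$ is a Bochner integral
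in $\cB_\rho^d$, and bounded operators commute with it. In particular,
\[
 \E_0\{\phi(Y_i)w^i(0;Y_i)(I-AQ)u^i(\cdot;Y_i)\}=(I-AQ)F_{i,\phi}=0
\]
for every $\phi$. So each of the countably many coefficients of
$(I-AQ)u^i(\cdot;y_i)$ vanishes for almost every $y_i$. This gives condition
(i) of Assumption \ref{a:factor} with
\[
 g^i(\theta;y_i)=w^i(\theta;y_i)\{Qu^i(\cdot;y_i)\}(\theta).
\]
On the polydisc of polyradius $\rho/2$, an element of $\cB_\rho$ and its
gradient are bounded by $K$ times its norm. The stated bounds on $g^i$, and
condition (ii), follow. Under the additional smoothness assumption, Cauchy's
estimates show that $y_i\mapsto u^i(\cdot;y_i)$ is continuously differentiable
into $\cB_\rho^d$, which gives the last claim.

It remains to prove (iii). Since $a_j=AQa_j$, we have $A(e_j-Qa_j)=0$. If some
element of $e_j-Qa_j$ were a unit, one generator would be redundant. Therefore
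\[
 e_j=(Qa_j)(0)=\E_0\{\phi_j(Y_{i_j})g^{i_j}(0;Y_{i_j})\},\qquad j=1,\dots,m.
\]
Consequently, $c^\tsp g^{i_j}(0;Y_{i_j})=0$ almost surely for all $j$ only if
$c=0$. That is, $\sum_j\E_\theta(g^{i_j}g^{i_j\tsp})$ is positive definite at
$\theta=0$. By \eqref{eq:ui}, its eigenvalues are bounded away from zero
nearby. Scores have mean zero, so near the origin
\[
 \sum_j\FI^{i_j}(\theta)
 =A(\theta)\sum_j\E_\theta(g^{i_j}g^{i_j\tsp})A(\theta)^\tsp
 \succeq K^{-1}A(\theta)A(\theta)^\tsp .
\]
Condition (iii) of Assumption \ref{a:analytic} now gives the result with
$n_0=\max_ji_j$.
\end{proof}

Assumption \ref{a:factor} also holds, with $m=d$, under Assumptions 1--4 of
\citet{EB22}. We take their critical vectors and orders $k_j$ not to depend on
$n$, as in their proof of Theorem 2.4. Let $V=[v_1,\dots,v_d]$ hold the
eigenvectors their Assumption 4 provides at $\theta_0$ for $n=1$. Part (ii) of
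that assumption and Taylor's theorem in the $j$th coordinate give
\[
 v_j^\tsp s^i(\theta;y_i)
 =\frac{(\theta_j-\theta_{0j})^{k_j-1}}{(k_j-1)!}\,g^i_j(\theta;y_i),
\]
where $g^i_j$ is an average of $\partial^{k_j-1}(v_j^\tsp s^i)/\partial
\theta_j^{k_j-1}$ over a segment. So we can take
$A=V\diag\{(\theta_j-\theta_{0j})^{k_j-1}/(k_j-1)!\}$. Their Assumption 2 and
Jensen's inequality give condition (ii) with $p=2+\delta$. Their Assumption
4(i) says $\cov(g^1)$ is positive definite at $\theta_0$, and then
\eqref{eq:ui} and their Assumption 3 give condition (iii). Part (i) of the next
theorem therefore contains their main result.

\subsection{Uniform coverage probability and its error}

Let $\Delta_n(\theta,t)=|\pr_\theta\{T_n(\theta)\le t\}
-\pr(\chi^2_{r(\theta)}\le t)|$.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{a:basic} holds, and Assumption \ref{a:factor} or
\ref{a:analytic} holds at every point of a compact $C\subseteq\Theta$. For any
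choice in Definition \ref{def:stat}, the following hold, with $K$ not depending
on $n$ or $\theta\in C$.
\begin{enumerate}
\item[(i)] $\sup_{\theta\in C}\sup_t\Delta_n(\theta,t)\to0$. In particular,
\eqref{eq:cover} holds.
\item[(ii)] If $p\ge3$, then $\sup_t\Delta_n(\theta,t)\le Kn^{-1/2}$.
\item[(iii)] If $p\ge4$ and the $Y_i$ are identically distributed, then
$\sup_t\Delta_n(\theta,t)$ is at most $Kn^{-r/(r+1)}$ when $r=r(\theta)\le4$,
and at most $K/n$ when $r\ge5$.
\item[(iv)] Suppose, in addition to the conditions of (iii), that $\gamma$ is
Lebesgue measure on a connected open set and that $g$ and $\nabla_yg$ are
jointly continuous. Then, for each $t_0<\infty$,
$\sup_{t\le t_0}\Delta_n(\theta,t)\le K/n$, whatever $r$ is.
\end{enumerate}
\end{thm}

The proof rests on the following representation. Given Assumption
\ref{a:factor}, put $S_n(\theta)=n^{-1/2}\sum_{i\le n}g^i(\theta;Y_i)$ and
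$\Sigma_n(\theta)=\cov_\theta\{S_n(\theta)\}$.

\begin{lem}\label{lem:rep}
Suppose Assumptions \ref{a:basic} and \ref{a:factor} hold, $\theta\in B$, and
$n\ge n_0$. Every sequence $\theta_k\to\theta$ in $\Theta$ has a subsequence
along which the orthogonal projectors onto the row spaces of $A(\theta_k)$
converge to a projector $\Pi$. Along any such subsequence, $\FI_n(\theta_k)$
eventually has rank $\tr\Pi$, and almost everywhere
\[
 T_n^+(\theta_k)\to S_n^\tsp(\Pi\Sigma_n\Pi)^+S_n.
\]
Here and in the following relations, all quantities are evaluated at $\theta$:
\begin{equation}\label{eq:Pi}
 \Pi A^\tsp=A^\tsp,\qquad \Pi\,\E_\theta(g^i)=0,\qquad
 \Pi\Sigma_n\Pi\succeq K^{-1}\Pi .
\end{equation}
\end{lem}

\begin{proof}
The set of projectors is compact, so the subsequence exists. At $\theta_k$ we
have $A\,\E(g^i)=0$ and $A\Sigma_nA^\tsp=\FI_n/n\succeq K^{-1}AA^\tsp$. Hence
\eqref{eq:Pi} holds at $\theta_k$ for the projector $\Pi_k$ onto the row space,
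and $\FI_n$ and $A$ have the same rank. Write $A(\theta_k)=CU$, where $C$ has
full column rank and $U$ has orthonormal rows. Then
\[
 T_n^+(\theta_k)=(US_n)^\tsp(U\Sigma_nU^\tsp)^{-1}US_n
 =S_n^\tsp(\Pi_k\Sigma_n\Pi_k)^+S_n .
\]
The first two moments of $g^i$ are continuous by \eqref{eq:ui}, so
\eqref{eq:Pi} passes to the limit. So does the last display, because
$(\Pi\Sigma\Pi)^+=(\Pi\Sigma\Pi+I-\Pi)^{-1}-(I-\Pi)$ is continuous on the set
where $\Pi\Sigma\Pi\succeq K^{-1}\Pi$.
\end{proof}

We also use three published bounds. Let $X_1,\dots,X_n\in\R r$ be independent
with mean zero, suppose $\bar X=n^{-1/2}\sum_iX_i$ has identity covariance
matrix, and put $\Delta=\sup_t|\pr(\|\bar X\|^2\le t)-\pr(\chi^2_r\le t)|$.
With $c_r$ depending only on $r$, \citet[Theorem 1.1]{R19} gives
$\Delta\le c_rn^{-3/2}\sum_i\E\|X_i\|^3$. For identically distributed $X_i$,
\citet{E45} gives $\Delta\le c_r(\E\|X_1\|^4)^{3/2}n^{-r/(r+1)}$, and
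\citet[Theorem 1.2]{GZ14} give $\Delta\le c_r\E\|X_1\|^4/n$ when $r\ge5$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:factor} and compactness, it suffices to work under
Assumption \ref{a:factor}, in a neighborhood of one point $\theta_0$, and with
$n\ge n_0$. Let $\Pi$ be as in Lemma \ref{lem:rep}. Choose an $r\times m$
matrix $L$ with $L\Pi=L$ and $L\Sigma_nL^\tsp=I_r$. By \eqref{eq:Pi},
$\|L\|\le K$, and
\begin{equation}\label{eq:X}
 T_n(\theta)=\|\bar X\|^2,\qquad X_i=Lg^i(\theta;Y_i),\qquad
 \E_\theta X_i=0,\qquad \E_\theta\|X_i\|^p\le K .
\end{equation}
Part (i) follows from Lyapunov's central limit theorem along arbitrary
sequences of parameters, after passing to subsequences with constant $r$. Parts
(ii) and (iii) follow from the bounds above.

For (iv), let $\phi$ be the characteristic function of $X_1$. We first show
that for each $b>0$ there is an $\eta>0$ such that
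\begin{equation}\label{eq:cramer}
 |\phi(x)|\le1-\eta\quad\text{for }\|x\|\ge b,
\end{equation}
for all $\theta$ near $\theta_0$ and all $L$ as above. Otherwise there are
$\theta_k\to\theta_0$, $L_k$, and $\|x_k\|\ge b$ with $|\phi_k(x_k)|\to1$.
Write $L_k^\tsp x_k=a_ku_k$ with $a_k>0$ and $\|u_k\|=1$, and put
$\varphi_k=u_k^\tsp g(\theta_k;\cdot)$. The variance of $\varphi_k$ is
$\|x_k\|^2/a_k^2$. It is bounded, and by \eqref{eq:Pi} it is bounded away from
zero. In particular, $a_k$ is bounded away from zero.

Pass to a subsequence with $u_k\to u$. By \eqref{eq:ui},
$u^\tsp g(\theta_0;\cdot)$ has positive variance, so one of its partial
derivatives is nonzero somewhere. On a small box, and for large $k$, the
corresponding partial derivative of $\varphi_k$ lies in absolute value between
two positive constants. Integrating along that coordinate shows that the part
of the box where $a_k\varphi_k$ is within $\epsilon$ of any given number,
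modulo $2\pi$, has volume at most $K\epsilon$. However, $|\phi_k(x_k)|\to1$ and
Scheff\'e's theorem give constants $c_k$ such that $a_k\varphi_k-c_k\to0$
modulo $2\pi$ in $\pr_{\theta_0}$-probability. As $f_{\theta_0}>0$, this also
holds in Lebesgue measure on the box. The contradiction proves
\eqref{eq:cramer}.

Next, choose $b$ small, depending only on the bound on fourth moments. For
$\|x\|\le b\sqrt n$, the real part of $n\log\phi(x/\sqrt n)$ is
$-\|x\|^2/2+O(\|x\|^4/n)$ and the imaginary part is $O(\|x\|^3/\sqrt n)$. Thus
\begin{equation}\label{eq:cf}
 \bigl|\operatorname{Re}\{\phi(x/\sqrt n)^n\}-e^{-\|x\|^2/2}\bigr|
 \le Kn^{-1}(\|x\|^4+\|x\|^6)e^{-\|x\|^2/4}.
\end{equation}
Let $\zeta_\pm$ be the indicators of the balls of radius
$\max(\sqrt t\pm1/n,0)$, convolved with $n^r\kappa(n\,\cdot)$, where $\kappa$
is a smooth even density on the unit ball. These functions bracket the
indicator of the ball of radius $\sqrt t$, and their standard normal
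expectations differ by at most $K/n$. For $t\le t_0$, their Fourier transforms
are real, even, bounded by $K$, and have $L^1$ norm at most $Kn^r$. By Fourier
inversion, \eqref{eq:cf}, and \eqref{eq:cramer}, $\E\zeta_\pm(\bar X)$ differs
from its standard normal counterpart by at most
$K/n+Kn^r\{(1-\eta)^n+e^{-b^2n/2}\}$. This proves (iv).
\end{proof}

The order $1/n$ in (iv) cannot be improved. If $Y_i\sim\rN(0,1+\theta^2)$ and
$r=1$, then $T_n$ is distributed as $(\chi^2_n-n)^2/(2n)$, and the Edgeworth
expansion gives
\[
 \pr_\theta(T_n\le x^2)-\pr(\chi^2_1\le x^2)
 =-\frac{e^{-x^2/2}}{\sqrt{2\pi}}\,\frac{2x^5-11x^3+3x}{9n}+o(1/n).
\]
The orders in (iii) are optimal for $r=1$ and $r\ge5$. Indeed, if $Y_i$
consists of $r$ independent Bernoulli variables with unknown means, all equal
to $1/2$, the distribution function of $T_n$ has jumps of order $n^{-1/2}$ when
$r=1$, and of order at least $1/n$ for every $r$.

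One might hope that smoothness alone gives \eqref{eq:cover}. It does not.

\begin{exm}\label{ex:smooth}
Let $\zeta$ be smooth, odd, and supported on $[-1,1]$, with $0\le\zeta\le1$ on
$[0,1]$ and $\zeta=1$ on $[1/4,3/4]$. For $\theta\in[0,1/2]$ and
$y\in(-1,1)$, put
\[
 f_\theta(y)=\frac12\Bigl\{1+\int_0^\theta e^{-1/t}\zeta(y/t)\,\dd t\Bigr\}.
\]
The model is identifiable, all derivatives of $\log f_\theta(y)$ are bounded,
and the only critical point is zero. As $\theta\to0$, uniformly in $y$,
\[
 s(\theta;y)=\{1+o(1)\}e^{-1/\theta}\zeta(y/\theta),\qquad
 \FI(\theta)=\{1+o(1)\}c\,\theta e^{-2/\theta},
\]
where $c=\int\zeta^2/2<1$. Under $\theta_n=1/(4n)$, the number of observations
in $(-\theta_n,\theta_n)$ is asymptotically Poisson with mean $1/4$. With
limiting probability at least $e^{-1/4}/8>0.097$, there is exactly one such
observation and it has $|\zeta(Y_i/\theta_n)|=1$. On that event
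$T_n(\theta_n)\to4/c>q_{1,0.95}$. The nominal 95\% region therefore has
limiting coverage at most $0.903$ along this sequence.
\end{exm}

\subsection{Nuisance parameters}

Now let $\theta=(\lambda,\psi)\in\R{d_1}\times\R{d_2}$, where $\psi$ is a
nuisance parameter, and put $\Theta(\lambda)=\{\psi:(\lambda,\psi)\in\Theta\}$.
Let $s_n^\psi$ and $\FI_n^\psi$ be the blocks of the score and information for
$\psi$, and define
\[
 T_n^\lambda(\theta)=T_n(\theta)
 -s_n^\psi(\theta)^\tsp\FI_n^\psi(\theta)^+s_n^\psi(\theta).
\]
At non-critical points this is the efficient score statistic of \citet{N59}.
Given an estimator $\hat\psi_n(\lambda)\in\Theta(\lambda)$, put
$\hat\theta=(\lambda,\hat\psi_n(\lambda))$ and
\[
 \mathcal R_n^\lambda(\alpha)=\{\lambda:T_n^\lambda(\hat\theta)\le
 q_{r(\hat\theta)-d_2,1-\alpha}\}.
\]
When $r\equiv d$, the test has $d_1$ degrees of freedom.

Below, subanalytic means globally subanalytic. We need the following facts
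\citep{DM96}. The class contains semialgebraic functions and restrictions of
analytic functions to compact boxes. It is closed under composition and under
definitions by first-order formulas, such as limits and boundaries. Bounded
subanalytic functions of one variable have one-sided limits, and boundaries of
subanalytic sets are Lebesgue null. Finally, the members of a subanalytic
family of sets have a bounded number of connected components.

\begin{assmp}\label{a:nuis}
The $Y_i$ are identically distributed, $\Theta$ is semialgebraic and locally
closed, and each $\Theta(\lambda)$ is convex. Definition \ref{def:stat} is used
with $\theta_k=\theta+v(\theta)/k$, for a semialgebraic $v$ such that
$\theta+tv(\theta)\in\Theta$ for small $t>0$, and $r(\theta)>d_2$. At the given
$\theta_0$:
\begin{enumerate}
\item[(i)] Assumption \ref{a:factor} holds with $B$ the intersection of
$\Theta$ and a box, and with $A$ subanalytic. For some $\kappa\in(0,1]$ and $G$
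with $\sup_{\theta\in B}\E_\theta\{G(Y_1)^p\}<\infty$,
\[
 \|g(\theta;y)\|\le G(y),\qquad
 \|g(\theta;y)-g(\theta';y)\|\le G(y)\|\theta-\theta'\|^\kappa .
\]
\item[(ii)] $J=\FI_1^\psi(\theta_0)$ is positive definite.
\item[(iii)] Under every sequence $\theta_n=(\lambda_n,\psi_n)\to\theta_0$, the
estimator $\hat\psi=\hat\psi_n(\lambda_n)$ is consistent and, with probability
tending to one,
\begin{equation}\label{eq:kkt}
 (\psi-\hat\psi)^\tsp s_n^\psi(\lambda_n,\hat\psi)\le0
 \quad\text{for all }\psi\in\Theta(\lambda_n).
\end{equation}
\end{enumerate}
\end{assmp}

Condition (i) follows from Assumption \ref{a:analytic} by Theorem
\ref{thm:factor}. It also holds in the setting of \citet{EB22} if their highest
derivatives have such a H\"older envelope. Allowing $\kappa=1/2$ lets nuisance
scale parameters be replaced by variances, which in that setting removes their
singularity. Condition \eqref{eq:kkt} holds for every local maximizer of the
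likelihood over $\Theta(\lambda_n)$, on the boundary or not. The projector onto
the row space of $A\{\theta+tv(\theta)\}$ is subanalytic in $(\theta,t)$. Its
limit $\Pi(\theta)$ as $t\downarrow0$ therefore exists and is subanalytic, so
$T_n$ is well defined.

\begin{thm}\label{thm:nuis}
If Assumption \ref{a:basic} holds and Assumption \ref{a:nuis} holds at every
point of a compact $C\subseteq\Theta$, then
\[
 \lim_{n\to\infty}\sup_{\theta\in C}\bigl|\pr_\theta\{\lambda\in
 \mathcal R_n^\lambda(\alpha)\}-(1-\alpha)\bigr|=0 .
\]
\end{thm}

The difficulty is that $\Pi$ can be discontinuous, so $\Pi(\hat\theta)$ can
remain random in the limit. We will show that it is asymptotically independent
of the residual. The first lemma is an expansion. Let $A_\psi$ be the last
$d_2$ rows of $A$, and put $\bar g(\theta)=\E_\theta\{g(\theta;Y_1)\}$,
$\Sigma(\theta)=\cov_\theta\{g(\theta;Y_1)\}$, and
$\bar S_n(\theta)=S_n(\theta)-\sqrt n\,\bar g(\theta)$. Where $\Sigma$ and
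$A_\psi$ have no argument they are evaluated at $\theta_0$. Put
$\Gamma=\Sigma A_\psi^\tsp$, so that $J=A_\psi\Gamma$.

\begin{lem}\label{lem:exp}
Under Assumptions \ref{a:basic} and \ref{a:nuis} and a sequence
$\theta_n\to\theta_0$, let $\hat h=\sqrt n(\hat\psi-\psi_n)$ and
$Z_n=\bar S_n(\theta_n)$. Then $\hat h=O_\pr(1)$ and
$\bar S_n(\hat\theta)=Z_n-\Gamma\hat h+o_\pr(1)$.
\end{lem}

\begin{proof}
Let $\mathbb G_n$ be the empirical process under $\theta_n$. Then
\[
 \bar S_n(\hat\theta)-Z_n
 =\mathbb G_n\{g(\hat\theta;\cdot)-g(\theta_n;\cdot)\}
 +\sqrt n\int g(\hat\theta;y)\{f_{\theta_n}(y)-f_{\hat\theta}(y)\}\,\gamma(\dd y).
\]
Consider one element of $g(\lambda_n,\psi;\cdot)-g(\theta_n;\cdot)$ for
$\|\psi-\psi_n\|\le\delta$. This class has envelope $F=\delta^\kappa G$. By the
H\"older condition, it is covered by $K\epsilon^{-d_2/\kappa}$ brackets of
$L^2$ size $\epsilon\|F\|_2$, for $\epsilon\le1$. The bracketing maximal
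inequality \citep[Corollary 19.35]{V98} bounds the expected supremum of
$|\mathbb G_n|$ over the class by $K\delta^\kappa$. By consistency, the first
term is $o_\pr(1)$.

With $\theta^t=\theta_n+t(\hat\theta-\theta_n)$, the second term equals
\[
 -\int_0^1\!\!\int g(\hat\theta;y)g(\theta^t;y)^\tsp A_\psi(\theta^t)^\tsp
 f_{\theta^t}(y)\,\gamma(\dd y)\,\dd t\;\hat h .
\]
By \eqref{eq:ui} and $A_\psi\bar g(\theta_0)=0$, this is
$-\{\Gamma+o_\pr(1)\}\hat h$. So the expansion holds with remainder
$o_\pr(1+\|\hat h\|)$. Multiplying by $A_\psi(\hat\theta)$ and using
$Z_n=O_\pr(1)$ gives
\begin{equation}\label{eq:spsi}
 n^{-1/2}s_n^\psi(\hat\theta)=A_\psi Z_n-J\hat h+o_\pr(1+\|\hat h\|).
\end{equation}
By \eqref{eq:kkt} with $\psi=\psi_n$, the left-hand side has a nonnegative
inner product with $\hat h$. Since $J$ is positive definite,
$\hat h=O_\pr(1)$.
\end{proof}

The second lemma says that a subanalytic family is uniformly close to step
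functions. Its counting argument goes back to Vitushkin \citep[see][]{YC04}.

\begin{lem}\label{lem:cubes}
Let $\varphi_a(h)$, $h\in\R k$, be bounded and jointly subanalytic in $(a,h)$.
For any cube in $\R k$ and $\epsilon>0$, there is a finite partition of it into
smaller cubes with the following property. For every $a$, the cubes on which
$\varphi_a$ oscillates by more than $\epsilon$ have total volume at most
$\epsilon$.
\end{lem}

\begin{proof}
Split the range into finitely many intervals of length at most $\epsilon$, and
let $\mathcal Z_a$ be the union of the boundaries of their preimages under
$\varphi_a$. This set is closed and null, and $\varphi_a$ oscillates by at most
$\epsilon$ on any cube that misses it. The intersection of $\mathcal Z_a$ with
any affine subspace has at most $N$ components, with $N$ independent of $a$.

Take a grid of mesh $\eta$, shifted so that no vertex is in $\mathcal Z_a$. A
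closed grid cube that meets $\mathcal Z_a$ has a face of least dimension
$j\ge1$ that does so. The relative boundary of that face misses $\mathcal Z_a$.
Its relative interior therefore contains a component of the intersection of
$\mathcal Z_a$ with the affine hull of the face. Only $O(\eta^{j-k})$ such
hulls meet the given cube, and each face belongs to at most $2^k$ grid cubes.
So $O(\eta^{1-k})$ grid cubes near the given cube meet $\mathcal Z_a$,
uniformly in $a$. Each of them meets at most $3^k$ cubes of the unshifted grid.
The total volume of these is $O(\eta)$, so a small $\eta$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nuis}]
It suffices to show that the coverage probability tends to $1-\alpha$ along a
subsequence of any sequence $\theta_n\to\theta_0\in C$. By Lyapunov's theorem,
$Z_n\rightsquigarrow Z\sim\rN(0,\Sigma)$. Define
\[
 \xi_n=\hat h+J^{-1}n^{-1/2}s_n^\psi(\hat\theta),\qquad R_n=Z_n-\Gamma\xi_n .
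\]
By \eqref{eq:spsi}, $\xi_n=J^{-1}A_\psi Z_n+o_\pr(1)$. Hence
$(\xi_n,R_n)\rightsquigarrow(\xi,R)$, where
$\xi=J^{-1}A_\psi Z\sim\rN(0,J^{-1})$ and $R=Z-\Gamma\xi$. These are jointly
normal and uncorrelated, so they are independent.

Intersect $\Theta$ with a small closed box centered at $\theta_0$, so that the
intersection is a compact subset of $B$. Let $\pi_\lambda$ be the projection
onto its slice at $\lambda$, in the norm $(x^\tsp Jx)^{1/2}$. The slice is
convex, and \eqref{eq:kkt} is the variational inequality that characterizes
this projection. Thus, with probability tending to one,
\[
 \hat\psi=\pi_{\lambda_n}(\psi_n+n^{-1/2}\xi_n),\qquad
 \Pi(\hat\theta)=\Pi_n(\xi_n),
\]
where $\Pi_n(h)=\Pi\{\lambda_n,\pi_{\lambda_n}(\psi_n+n^{-1/2}h)\}$. The
non-random maps $\Pi_n$ belong to a single subanalytic family, indexed by
$(\lambda_n,\psi_n,n^{-1/2})$.

Pass to a subsequence along which
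$(\Pi(\hat\theta),R_n,\xi_n-\hat h)\rightsquigarrow(\Pi_*,R,\delta_*)$. We
claim $\Pi_*$ and $R$ are independent. Let $a$ be a polynomial in the elements
of a projector, let $b$ be bounded and continuous, and fix $\epsilon>0$. Apply
Lemma \ref{lem:cubes} to $a\circ\Pi_n$ on a cube that contains $\xi$ with
probability at least $1-\epsilon$. This gives cubes $Q_1,\dots,Q_l$ not
depending on $n$. We have $\pr(\xi_n\in Q_j)\to\pr(\xi\in Q_j)$ for each $j$,
and $\xi$ has a bounded density. So there are bounded constants $c_{nj}$ with
\[
 \limsup_{n\to\infty}\E\Bigl|a\{\Pi_n(\xi_n)\}
 -\sum_{j=1}^lc_{nj}1(\xi_n\in Q_j)\Bigr|\le K\epsilon,
\]
where $K$ does not depend on $\epsilon$. The covariance of each indicator with
$b(R_n)$ tends to zero. Letting $\epsilon\to0$ gives
$\cov\{a(\Pi_*),b(R)\}=0$. Polynomials are dense among continuous functions on
the compact set of projectors, so the claim follows.

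By Lemma \ref{lem:rep}, $T_n^\lambda(\theta)=\bar S_n(\theta)^\tsp H(\theta)
\bar S_n(\theta)$ near $\theta_0$, where, with everything evaluated at
$\theta$,
\[
 H=(\Pi\Sigma\Pi)^+-A_\psi^\tsp(A_\psi\Sigma A_\psi^\tsp)^{-1}A_\psi .
\]
This is a continuous function of $(\Pi,\Sigma,A_\psi)$ on the relevant set. Let
$H_*$ be its value at $\Pi_*$, $\Sigma(\theta_0)$, and $A_\psi(\theta_0)$. By
\eqref{eq:Pi}, almost surely $\Pi_*A_\psi^\tsp=A_\psi^\tsp$ and
$\Pi_*\Sigma\Pi_*\succeq K^{-1}\Pi_*$. It follows that $H_*\Gamma=0$, and that
$\Sigma^{1/2}H_*\Sigma^{1/2}$ is an orthogonal projector of rank
$\tr\Pi_*-d_2$. Lemma \ref{lem:exp} gives
$\bar S_n(\hat\theta)=R_n+\Gamma(\xi_n-\hat h)+o_\pr(1)$, and so
\[
 \{T_n^\lambda(\hat\theta),r(\hat\theta)\}\rightsquigarrow
 (R^\tsp H_*R,\tr\Pi_*).
\]
For each fixed value of $\Pi_*$, $H_*\Gamma=0$ shows that $R^\tsp H_*R$ is
distributed as $Z^\tsp H_*Z$, which is chi-square with $\tr\Pi_*-d_2\ge1$
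degrees of freedom. By independence, this is also its conditional distribution
given $\Pi_*$. The coverage probability therefore tends to $1-\alpha$.
\end{proof}

In regular models any root-$n$ consistent nuisance estimator can be used
\citep{N59}. The next example shows this is false near critical points, and
that Theorem \ref{thm:nuis} covers cases where the efficient information is not
stable.

\begin{exm}\label{ex:iv}
Let $Y_i=(Y_{i1},Y_{i2})$ be normal with mean $(\psi,\lambda\psi)$ and identity
covariance matrix, where $\lambda\in\R{}$, $\psi\in\R k$, and $k\ge2$. This is
the model behind the test of \citet{K02}. The nuisance information is
$(1+\lambda^2)I_k$, and Theorem \ref{thm:nuis} applies to the maximum
likelihood estimator. The efficient information is
$\|\psi\|^2/(1+\lambda^2)$. When $\|\psi_n\|=n^{-1/2}$, the ratio of its
estimate to its true value does not tend to one, so Assumption 3 of
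\citet{SE26a} fails.

Now use instead the unbiased, root-$n$ consistent estimator
$\check\psi=\bar Y_1+c(\bar Y_2-\lambda\bar Y_1)$, where $\bar Y_1$ and
$\bar Y_2$ are the sample means of the two blocks. Under $\theta=0$,
\[
 T_n^\lambda(0,\check\psi)=n(\check\psi^\tsp\bar Y_2)^2/\|\check\psi\|^2
 \sim\{(Z_1+cZ_2)^\tsp Z_2\}^2/\|Z_1+cZ_2\|^2
\]
for independent $Z_1,Z_2\sim\rN(0,I_k)$. As $c\to\infty$ this tends to
$\chi^2_k$, whereas the reference distribution is $\chi^2_1$. For large $k$ and
$c$, the coverage is arbitrarily close to zero for every $n$.
\end{exm}

Nor can condition (ii) of Assumption \ref{a:nuis} be removed.

\begin{exm}\label{ex:sing}
Let $Y_i$ be bivariate normal with mean $(\psi^2,\lambda\psi)$ and identity
covariance matrix, where $(\lambda,\psi)\in\R2$. Use the maximum likelihood
estimator and $v=(0,1)$. On $C=[0,1]\times\{0\}$ the assumptions of Theorem
\ref{thm:nuis} hold, except that the nuisance information $4\psi^2+\lambda^2$
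vanishes at the origin. Take $\theta_n=(1/n,0)$. Almost surely $\hat\psi\ne0$,
so $\hat\theta$ is non-critical, and the nuisance score vanishes there. With
$Z=\sqrt n\,\bar Y\sim\rN(0,I_2)$ and $x=n^{1/4}\psi$,
\[
 T_n^\lambda(\hat\theta)=\min_x\{(Z_1-x^2)^2+(Z_2-n^{-3/4}x)^2\}
 \rightsquigarrow\min(Z_1,0)^2+Z_2^2 .
\]
The limit is an equal mixture of $\chi^2_1$ and $\chi^2_2$. The nominal 95\%
region has limiting coverage about $0.902$.
\end{exm}

\section{Inference near critical points in mixed models}\label{sec:mixed}

Let $Y_i$ be the responses in cluster $i$. We assume cluster sizes and the
design matrices $X_i$ and $Z_i$ are bounded. The designs may be fixed, or
random with a distribution free of $\theta$, in which case they are part of the
observation.

\subsection{Analytic mixed models}

We consider two classes. The first is the linear mixed model
\begin{equation}\label{eq:lmm}
 Y_i\sim\rN(X_i\beta,\;Z_i\Psi Z_i^\tsp+\sigma^2I),
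\end{equation}
where $\beta$, $\Psi\succeq0$, and $\sigma^2>0$ are real-analytic functions of
$\theta$. Cholesky and reduced-rank parameterizations are included. In the
second, given a bounded random effect $W_i$, the responses are independent
members of a fixed exponential family, with joint density
\begin{equation}\label{eq:glmm}
 h(y;\eta)=\exp\{y^\tsp\eta-c(\eta)\},\qquad \eta=X_i\beta+Z_i\Lambda W_i .
\end{equation}
Here $\beta$ and $\Lambda$ are real-analytic in $\theta$. For $\theta$ near
$\theta_0$, we assume $\eta$ stays in a compact subset of the interior of the
natural parameter space. Either the distribution of $W_i$ is fixed, or $W_i$
takes finitely many values with positive probabilities that are real-analytic
in $\theta$. The latter case includes finite mixtures with unknown weights and
locations, also when components coincide.

\begin{prop}\label{prop:analytic}
In models \eqref{eq:lmm} and \eqref{eq:glmm}, Assumption \ref{a:basic} holds,
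and conditions (i) and (ii) of Assumption \ref{a:analytic} hold for every $p$.
\end{prop}

\begin{proof}
For \eqref{eq:lmm}, take $w^i=1$. The score is a quadratic polynomial in $y_i$.
Its coefficients are holomorphic and uniformly bounded on a small polydisc,
because $\sigma^2>0$. Normal vectors have all moments, so the claim follows.

For \eqref{eq:glmm}, take $w^i=1/f^i_\theta$ and $u^i=\nabla f^i_\theta$. On a
polydisc of small radius $\epsilon$, the quantities $\eta$ and $c(\eta)$ change
by at most $K\epsilon$. Integrating over the random effect gives
\[
 |f^i_z(y)|\le Ke^{K\epsilon\|y\|}f^i_{\theta_0}(y),\qquad
 f^i_\theta(y)\ge K^{-1}e^{-K\epsilon\|y\|}f^i_{\theta_0}(y),
\]
for complex $z$ and real $\theta$ in the polydisc, with $K$ independent of
$\epsilon$. On the polydisc of half the radius, Cauchy's estimates then give
$M_i(y)\le K_\epsilon e^{4K\epsilon\|y\|}$. Under $\theta_0$, $\|Y_i\|$ has an
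exponential moment bounded uniformly in $i$. For small enough $\epsilon$, this
and the first inequality give condition (ii). They also justify differentiating
under the integral, so the score has mean zero.
\end{proof}

Theorem \ref{thm:main} thus applies whenever the clusters are identically
distributed, or more generally satisfy condition (iii) of Assumption
\ref{a:analytic}. It is not necessary to locate the critical points, and the
model need not be identifiable.

\subsection{Normal random effects in generalized linear mixed models}

With normal random effects, the density need not be analytic where their
covariance matrix is singular. Assumption \ref{a:factor} can then be verified
directly.

\begin{prop}\label{prop:glmm}
Suppose the clusters are identically distributed, with linear predictor
$X\beta+ZU$ and $U\sim\rN(0,\Psi)$, where $\beta$ and $\Psi\succeq0$ are
real-analytic in $\theta$. Suppose the responses are conditionally independent
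and either Poisson with log link, or binomial with logit link and a fixed
number of trials, at least two. Then Assumption \ref{a:basic} holds. Assumption
\ref{a:factor} holds at every point and for every $p$, with $A$ analytic and
with $g$ satisfying the bounds in Assumption \ref{a:nuis}(i) for $\kappa=1$.
\end{prop}

\begin{proof}
Let $\bar h(y;\eta,\Omega)=\E\,h(y;t)$ for $t\sim\rN(\eta,\Omega)$, where
$h(y;t)$ is the conditional probability of $y$. The likelihood is $\bar h$ at
$\eta=X\beta$ and $\Omega=Z\Psi Z^\tsp$. By the heat equation, the score for
$(\beta,\Psi)$ in the direction $(b,V)$ is $\mathcal D\bar h/\bar h$, where
\[
 \mathcal D=(Xb)^\tsp\nabla_\eta+\tfrac12\tr(ZVZ^\tsp\nabla^2_\eta).
\]
These scores and their derivatives are polynomials in the ratios of
$\eta$-derivatives of $\bar h$, of order at most four, to $\bar h$. For
binomial responses the ratios are locally bounded.

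For Poisson responses, put $y_\bullet=\sum_jy_j$ and $x=\sum_je^{t_j}$. The
derivatives of $h$ of order at most four are bounded by
$K(1+y_\bullet+x)^4h$. Also, $h\le2^{y_\bullet}e^{-x/2}$ and, locally
uniformly, $\bar h\ge\exp\{-K(1+y_\bullet)^2\}$. Splitting the expectation
according to whether $x$ exceeds a large multiple of $(1+y_\bullet)^2$ bounds
the ratios by $K(1+y_\bullet)^8$. The responses have all moments, locally
uniformly. This gives the required envelopes and justifies differentiating
under sums.

Suppose the score in the direction $(b,V)$ vanishes almost surely, and let
$\mu$ be the inverse link. Multiply the score by $Y_j$, $Y_j(Y_j-1)$, and
$Y_jY_k$ for $j\ne k$, and take expectations given $(X,Z)$. This gives
\[
 \E\,\mathcal D\mu(t_j)=\E\,\mathcal D\{\mu(t_j)^2\}
 =\E\,\mathcal D\{\mu(t_j)\mu(t_k)\}=0 ,
\]
where $\mathcal D$ now acts on $t$. Put $a=(Xb)_j$, $e=(ZVZ^\tsp)_{jj}/2$, and
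$\tau^2=\Omega_{jj}$. If $\tau=0$, then
$\mathcal D(\mu^2)-2\mu\mathcal D\mu=2e(\mu')^2$ shows $e=0$. If $\tau>0$,
integration by parts gives $\E(\mu'\ell)=\E(\mu\mu'\ell)=0$, where
$\ell(t)=a+e(t-\eta_j)/\tau^2$. Were $e\ne0$, $\ell$ would have a root $t_0$.
The function $\{\mu-\mu(t_0)\}\mu'\ell$ would then have mean zero and a strict
constant sign away from $t_0$, which is impossible. So $e=0$ in both cases, and
then $a=0$. The third equation now reads
$(ZVZ^\tsp)_{jk}\E\{\mu'(t_j)\mu'(t_k)\}=0$, so $(ZVZ^\tsp)_{jk}=0$.

The directions with vanishing score thus form the subspace
$\{(b,V):Xb=0,\ ZVZ^\tsp=0\text{ almost surely}\}$, which does not depend on
$\theta$. Let $g$ consist of the scores along a basis for its orthogonal
complement. Then $\cov_\theta(g)$ is positive definite and continuous, and the
chain rule gives $s=Ag$ with $A$ analytic.
\end{proof}

For Bernoulli responses, the same proof applies at every point where the
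information for $(\beta,\Psi)$ is nonsingular, however singular the information
for $\theta$ is.

\section{Final remarks}\label{sec:final}

In analytic models with a moment envelope, singular information does not affect
the validity of the score test, or the order of the bounds on its error.
Examples \ref{ex:smooth}--\ref{ex:sing} rule out three natural extensions: to
smooth models, to general nuisance estimators, and to singular nuisance
information. In the last case a conservative procedure remains available. At
the true parameter, $T_n^\lambda$ has the form \eqref{eq:X} whatever the rank
of $\FI^\psi_n$, with $r$ reduced by that rank. Retaining $\lambda$ whenever
some $\psi$ passes this test therefore gives asymptotic coverage at least
$1-\alpha$, uniformly on compact sets. This is the projection approach that
\citet{CZ11} refine.

Some questions are left open. For discrete data and $2\le r\le4$ we do not
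obtain the optimal rate. It is unknown even in regular models, and for $r=2$ it
is tied to the Gauss circle problem \citep{GZ14}. We have not verified
Assumption \ref{a:factor} for Bernoulli responses with normal random effects at
points where the information for $(\beta,\Psi)$ is itself singular. Crossed
random effects outside the linear mixed model are not covered. Finally, our
constants are not explicit, and the results concern coverage only, not the size
of the regions.

\end{document}
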